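\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title[Bases of translates]{Schauder bases and order bases of translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\Big\lVert#1\Big\rVert}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ku}{\mathcal}
\newcommand{\ov}{\overline}
\newcommand{\spa}{\mathsf{span}}
\newcommand{\dist}{\mathsf{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\subjclass[2020]{Primary: 46B15, 42C30, Secondary: 46B42, 46E30}
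\keywords{Schauder bases, translates, Olson--Zalik conjecture, order bases, positive bases}

\begin{abstract}
We answer three questions on coordinate systems in the Banach lattices $L_p(\R)$. Firstly, $L_2(\R)$ has a Schauder basis consisting of translates of a single function. This disproves a conjecture made by Olson and Zalik in 1992. The basis constant can be taken arbitrarily close to $1$.

Secondly, $L_p(\R)$ has a Schauder basis of non-negative functions for every $1<p<\infty$. Finally, for finite $p$, the space $L_p(\R)$ has an order basis of translates if and only if $p>2$. In that range one can use the translates $f(t-2^n)$ of a non-negative function. In particular, Schauder bases of translates exist for all $2\leqslant p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers three questions about which coordinate systems exist in $L_p(\R)$. The first concerns the translates $T_\lambda f(t)=f(t-\lambda)$ of one function. Olson and Zalik \cite{OZ} proved that no sequence $(T_{\lambda_n}f)$ is a Riesz basis for $L_2(\R)$, and conjectured that no such sequence is even a Schauder basis. The same question for $L_p(\R)$ is considered in \cite{OSSZ,FOSZ}. To our knowledge, it has remained open for every $1<p<\infty$.

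Earlier work approaches the problem from two sides. There is no frame of translates in $L_2(\R)$ \cite{CDH}, and there is no unconditional basis of translates in any $L_p(\R)$ \cite{OZ,OSSZ,FOSZ}. On the other hand, uniformly separated translates can be complete in $L_2(\R)$ \cite{Ol}. They can form an unconditional Schauder frame when $p>2$ \cite{FOSZ}, and Lev and Tselishchev showed that they can form a Schauder frame whenever $p>1$ \cite{LT1,LT2}. A Schauder frame provides convergent expansions, but these need not be unique. Our first result shows that uniqueness can also be achieved, so that the conjecture is false.

\begin{theorem}\label{theoremA}
For every $f_0\in L_2(\R)$ and $\eps>0$, there are $f\in L_2(\R)$ with $\norm{f-f_0}_2<\eps$ and real numbers $\lambda_n$ such that $(T_{\lambda_n}f)_{n=1}^\infty$ is a Schauder basis for $L_2(\R)$ with basis constant at most $1+\eps$.
\end{theorem}

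The constant cannot be $1$, since a monotone basis for a Hilbert space is orthogonal. As in \cite{LT1,LT2}, we pass to exponentials in a weighted $L_2$ space and approximate a given function by high frequencies outside a small exceptional set. The difficulty is to keep the partial sums of \emph{every} linear combination bounded. Rather than making the weight small on the exceptional set, we multiply it there by a Riesz product. This forces a second family of exponentials to cancel the first on that set. The cancellation is modelled on the classical conditional basis for $\ell_2$ in \cite[Proposition~2.b.11]{LiTz}, and this controls the partial sums.

The remaining questions involve the lattice structure. A sequence $(x_n)$ is an \emph{order basis} for a Banach lattice if every vector has a unique order convergent expansion $\sum a_nx_n$; see \cite{GKP,TT,ARTT}. In $L_p(\R)$, order convergence is almost everywhere convergence with a majorant in $L_p(\R)$. Avil\'es, Rosendal, Taylor and Tradacete \cite[Theorem~A]{MOC} proved that an order basis with dense span in any Banach lattice is a Schauder basis and satisfies the maximal inequality
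\begin{equation}\label{eq:max}
\Norm{\bigvee_{m=1}^N\Big|\sum_{n=1}^ma_nx_n\Big|}\leqslant C\Norm{\sum_{n=1}^Na_nx_n}
\end{equation}
for some constant $C$ and all $N$ and $a_1,\ldots,a_N$.

One may also ask that the basis vectors be positive. Such Schauder bases were constructed in $L_1$ by Johnson and Schechtman \cite{JS} and in $L_2$ by Freeman, Powell and Taylor \cite{FPT}. Their existence for all other $p$ is recorded as open in \cite{BFOT}. Our next theorem settles this.

\begin{theorem}\label{theoremB}
For every $1<p<\infty$, the space $L_p(\R)$ has a Schauder basis consisting of non-negative functions. If $p\geqslant2$, it can be chosen to be an order basis.
\end{theorem}

Our final result determines when translates can form an order basis.

\begin{theorem}\label{theoremC}
Let $1\leqslant p<\infty$. Then $L_p(\R)$ has an order basis of the form $(T_{\lambda_n}f)$ if and only if $p>2$. For $p>2$, there is a non-negative $f\in L_p(\R)$ such that $(T_{2^n}f)_{n=1}^\infty$ is an order basis, and hence a Schauder basis, for $L_p(\R)$.
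\end{theorem}

The proof of Theorem~B takes from \cite{FPT} the idea of absorbing a signed function into a conditional positive sequence. An exchange of one vector then makes that sequence span a complemented block. The generator in Theorem~C is assembled from distant small copies of basis vectors, as in \cite{FOSZ}, and an additional recursion removes the redundancy. Theorems~A and C show that in $L_2(\R)$ translates can form a Schauder basis but not an order basis. We do not decide whether Schauder bases of translates exist when $1<p<2$.

Section~\ref{sec:prelim} fixes notation and collects some standard facts. Section~\ref{sec:block} constructs the finite blocks of exponentials, which Section~\ref{sec:A} assembles to prove Theorem~A. Theorems~B and C are proved in Sections~\ref{sec:B} and~\ref{sec:C}.

\section{LLM Usage}

The proofs and the text of this paper were produced by a large language model. They have not been formalized in a proof assistant.

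\section{Preliminaries}\label{sec:prelim}

Scalars are real, and $p'$ is the exponent conjugate to $p$. We write $[x_n]$ for the closed linear span of $(x_n)$. A finite or infinite sequence of non-zero vectors is \emph{$K$-basic} if
\[
\Norm{\sum_{n\leqslant m}a_nx_n}\leqslant K\Norm{\sum_{n\leqslant N}a_nx_n}\qquad(m\leqslant N)
\]
for all scalars $a_n$. A $K$-basic sequence with dense span is a Schauder basis with constant at most $K$. The unit vectors of $\ell_p^n$ are denoted by $e_j$, and $Q_k$ is the projection onto the first $k$ coordinates.

\begin{prop}\label{prop:order}
Let $1\leqslant p<\infty$. A sequence of non-zero vectors is an order basis for $L_p(\R)$ if and only if it has dense span and satisfies \eqref{eq:max}. In that case it is a Schauder basis.
\end{prop}

\begin{proof}
In $L_p(\R)$, order convergence implies norm convergence. An order basis therefore has dense span, and the result of \cite{MOC} quoted above applies. Conversely, \eqref{eq:max} and density of the span give a Schauder basis. By \cite[Theorem~2.1]{TT}, the expansions with respect to a basic sequence satisfying \eqref{eq:max} are order convergent. Order expansions are unique because they converge in norm.
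\end{proof}

By a \emph{weight} we mean an even function $w\in L_1(\R)$ which is strictly positive almost everywhere. Let $H(w)$ be the real Hilbert space of complex functions $g\in L_2(w\,dx)$ satisfying $g(-x)=\ov{g(x)}$. Its inner product $\langle g,h\rangle_w=\int g\ov h\,w\,dx$ is real valued. Put $\chi_\lambda(x)=e^{i\lambda x}$, and let $\ku P$ be the real linear span of all the $\chi_\lambda$. These functions are linearly independent in $H(w)$. Those with $\lambda$ rational span a dense subspace, by continuity and uniqueness of the Fourier transform on $L_1(\R)$.

Normalize the Fourier transform to be unitary, with $\widehat{T_\lambda f}=\chi_\lambda\hat f$. If $f\in L_2(\R)$ and $w=|\hat f|^2$ is a weight, then the map taking $g$ to the inverse transform of $g\hat f$ is an isometry of $H(w)$ onto $L_2(\R)$. It sends $\chi_\lambda$ to $T_\lambda f$.

All tori carry their Haar probability measure.

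\begin{lemme}\label{lem:equi}
Let $w$ be a weight and $\Psi$ a bounded continuous function on $\R\times\T^d$. Put $\omega_\tau(x)=(e^{i\tau x},e^{i\tau^2x},\ldots,e^{i\tau^dx})$. Then
\[
\lim_{\tau\to\infty}\int_\R\Psi\big(x,\omega_\tau(x)\big)w(x)\,dx=\int_\R\int_{\T^d}\Psi(x,\omega)w(x)\,d\omega\,dx.
\]
\end{lemme}

\begin{proof}
For functions $g(x)\omega_1^{k_1}\cdots\omega_d^{k_d}$ with $g$ bounded and measurable, this is the Riemann--Lebesgue lemma, since $|k_1\tau+\cdots+k_d\tau^d|\to\infty$ unless all $k_j$ vanish. On $[-a,a]\times\T^d$, the function $\Psi$ is a uniform limit of sums of such functions. The region $|x|>a$ contributes at most $\norm\Psi_\infty\int_{|x|>a}w$ to either integral.
\end{proof}

\begin{lemme}\label{lem:matrix}
Let $A$ be the $n\times n$ matrix with $A_{ts}=1/(t-s)$ for $t>s$ and $A_{ts}=0$ otherwise. Let $b_s=\sum_tA_{ts}$.
\begin{enumerate}
\item Every row and every column of $A$ has Euclidean norm less than $4/3$.
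\item $\norm{AQ_k-Q_kA}\leqslant\pi$ on $\ell_2^n$ for every $k$.
\item $\norm b_2^2/n\to\infty$ as $n\to\infty$.
\end{enumerate}
\end{lemme}

\begin{proof}
For (1), note that $\pi/\sqrt6<4/3$. As $A$ is lower triangular, we have $AQ_k-Q_kA=(I-Q_k)AQ_k$. Up to the order of its columns, the non-zero block of this matrix is a section of the Hilbert matrix $\big(1/(i+j+1)\big)_{i,j\geqslant0}$, so (2) is Hilbert's inequality. Finally, $b_s\geqslant\log(n/2)$ for $s\leqslant n/2$.
\end{proof}

\section{Generalities on blocks of weighted exponentials}\label{sec:block}

Fix $0<\eps<1$ and a number $\gamma$ with $(1+\eps^2)^{-1/2}<\gamma<1$. The purpose of this section is to prove the following statement. It is essential that the bounds in (b) and (d) do not deteriorate as $\delta\to0$.

\begin{prop}\label{prop:block}
Let $w$ be a weight, $E\subseteq\ku P$ a finite-dimensional subspace, and $y\in\ku P$ a unit vector of $H(w)$ orthogonal to $E$. For every $\delta>0$, there are a weight $w'$ and real numbers $\lambda_1,\ldots,\lambda_m$ such that, with $G=\spa\{\chi_{\lambda_j}\}$,
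\begin{enumerate}
\item[(a)] $\norm{w'-w}_1<\delta$,
\item[(b)] $(\chi_{\lambda_j})_{j=1}^m$ is $(1+9\eps)$-basic in $H(w')$,
\item[(c)] $|\langle g,h\rangle_{w'}|\leqslant\delta\norm g_{w'}\norm h_{w'}$ for all $g\in G$ and $h\in E$,
\item[(d)] $\dist_{w'}(y,G)<\gamma$.
\end{enumerate}
\end{prop}

By homogeneity, we may assume that $\int w=1$. We first carry out the construction on the product of $\R$ with a torus and then return to $\R$ through Lemma~\ref{lem:equi}.

Write $y=\sum_{r=1}^Ry_r\chi_{\nu_r}$ with $y_r\in\R$, and put $\kappa=\sum_ry_r^2>0$. With $A$ and $b$ as in Lemma~\ref{lem:matrix}, set
\[
\sigma=\norm b_2,\qquad N=1+\sigma^2/\kappa.
\]
By Lemma~\ref{lem:matrix}(3), we can fix $n$ so large that $N\geqslant2$ and $4nR/N<\delta$. Let $F\colon\T\to[0,\infty)$ be the tent function of integral $1$ supported on the arc of measure $4/(3N)$ centred at $1$. Then $F(\ov z)=F(z)$ and $\int F^2=N$.

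Give $\R\times\T^{nR}$ the probability measure $P_0=w(x)\,dx\,dz$, where $z=(z_{t,r})$ with $t\leqslant n$ and $r\leqslant R$. The functions
\begin{equation}\label{eq:chars}
\chi_{\nu_r}(x)\,z_{t,r}^k\qquad(t\leqslant n,\; r\leqslant R,\; k\in\Z\setminus\{0\})
\end{equation}
are orthonormal in $L_2(P_0)$ and orthogonal to every function of $x$ alone. Let $V_t$ be the closed real span of those with a given $t$, and let $V=V_1\oplus\cdots\oplus V_n$. Since $F$ has real Fourier coefficients, the function
\[
\xi_t=\frac1\sigma\sum_{r=1}^Ry_r\chi_{\nu_r}(x)\big(F(z_{t,r})-1\big)
\]
belongs to $V_t$. Moreover, $\norm{\xi_t}^2=\kappa(N-1)/\sigma^2=1$. Hence $Je_t=\xi_t$ defines an isometry $J\colon\ell_2^n\to V$.

Let $B$ be the set on which $F(z_{t,r})\neq0$ for at least one pair $(t,r)$. Then
\begin{equation}\label{eq:B}
2P_0(B)\leqslant\frac{8nR}{3N}<\delta,
\end{equation}
and each $\xi_t+y/\sigma$ vanishes outside $B$. So do the bounded continuous functions
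\begin{equation}\label{eq:mu}
\mu_s=\eps\sum_{t=1}^nA_{ts}\Big(\xi_t+\frac y\sigma\Big)=\eps JAe_s+\frac{\eps b_s}\sigma\,y\qquad(s\leqslant n).
\end{equation}
Choose $L\in\N$ with $|\mu_s|\leqslant\sqrt L/4$ everywhere for all $s$. Introduce further variables $\zeta_{s,l}\in\T$ for $s\leqslant n$ and $l\leqslant L$, and define
\[
W(x,z,\zeta)=\prod_{s=1}^n\prod_{l=1}^L\Big(1+\frac2{\sqrt L}\operatorname{Re}\big(\ov{\mu_s(x,z)}\,\zeta_{s,l}\big)\Big).
\]
Each factor lies in $[1/2,3/2]$, so $W$ is bounded, continuous and strictly positive. Since $\mu_s(-x,\ov z)=\ov{\mu_s(x,z)}$, we have
\begin{equation}\label{eq:sym}
W(-x,\ov z,\ov\zeta)=W(x,z,\zeta).
\end{equation}
Also, $\int W\,d\zeta=1$ at every point $(x,z)$, and $W=1$ when $(x,z)\notin B$. By \eqref{eq:B},
\begin{equation}\label{eq:cost}
\iint|W-1|\,dP_0\,d\zeta<\delta.
\end{equation}

Let $P=W\,dP_0\,d\zeta$. Its $(x,z)$-marginal is $P_0$, so $L_2(P_0)$ is isometrically contained in $L_2(P)$. Given $(x,z)$, the variables $\zeta_{s,l}$ are independent under $P$, with means $\mu_s/\sqrt L$. Thus the functions
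\[
g_{s,l}=\zeta_{s,l}-\mu_s/\sqrt L
\]
are orthogonal to each other and to $L_2(P_0)$, and $15/16\leqslant\norm{g_{s,l}}^2\leqslant1$. In the next two lemmas, norms and orthogonality refer to $L_2(P)$.

\begin{lemme}\label{lem:decomp}
Let $h=v+\sum_{s,l}a_{s,l}\zeta_{s,l}$ with $v\in V$ and $a_{s,l}\in\R$, and put $c_s=L^{-1/2}\sum_la_{s,l}$. Then
\begin{equation}\label{eq:decomp}
h=(v+\eps JAc)+\frac{\eps\langle b,c\rangle}\sigma\,y+\sum_{s,l}a_{s,l}g_{s,l},
\end{equation}
and the three summands are mutually orthogonal. Furthermore, $h$ is orthogonal to $E$ and
\begin{equation}\label{eq:coef}
\norm c_2\leqslant\norm a_2\leqslant\tfrac4{\sqrt{15}}\norm h.
\end{equation}
\end{lemme}

\begin{proof}
We have $\sum a_{s,l}\zeta_{s,l}=\sum_sc_s\mu_s+\sum a_{s,l}g_{s,l}$, so \eqref{eq:decomp} follows from \eqref{eq:mu}. The first summand is in $V$, the second is a function of $x$, and the third is orthogonal to $L_2(P_0)$. All three are orthogonal to $E$, the second by our assumption on $y$. The first inequality in \eqref{eq:coef} is Cauchy--Schwarz. The second comes from the third summand.
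\end{proof}

For $k_0\in\N$, let $\Phi$ be the finite sequence consisting of the $\zeta_{s,l}$ and of the functions \eqref{eq:chars} with $|k|\leqslant k_0$. We list it in $n$ rounds. Round $t$ contains first the chosen functions from $V_t$, in any order, and then $\zeta_{t,1},\ldots,\zeta_{t,L}$.

\begin{lemme}\label{lem:model}
The sequence $\Phi$ is $(1+8\eps)$-basic. If $k_0$ is large enough, then $\dist(y,\spa\,\Phi)<\gamma$.
\end{lemme}

\begin{proof}
Let $h=v+\sum a_{s,l}\zeta_{s,l}$ be a linear combination of $\Phi$, and let $h'=v'+\sum a'_{s,l}\zeta_{s,l}$ be a partial sum ending in round $j$. Define $c$ and $c'$ from $a$ and $a'$ as in Lemma~\ref{lem:decomp}. Let $\Pi$ be the orthogonal projection of $V$ onto the sum of $V_1,\ldots,V_{j-1}$ and the span of those functions from $V_j$ which occur in the partial sum. With $Q=Q_{j-1}$, we have
\[
v'=\Pi v,\qquad c'=Qc+c'_je_j,\qquad\Pi Jd=JQd+d_j\Pi\xi_j\quad(d\in\ell_2^n).
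\]
Put $h''=\Pi(v+\eps JAc)+\sum a'_{s,l}g_{s,l}$. The orthogonality in \eqref{eq:decomp} gives $\norm{h''}\leqslant\norm h$. Applying \eqref{eq:decomp} to $h'$, we obtain
\begin{align*}
\frac{h'-h''}\eps&=JAc'-\Pi JAc+\frac{\langle b,c'\rangle}\sigma\,y\\
&=J(AQ-QA)c+c'_jJAe_j-(Ac)_j\Pi\xi_j+\frac{\langle b,c'\rangle}\sigma\,y.
\end{align*}
Both $c$ and $c'$ have norm at most $\norm a_2$. Hence, by Lemma~\ref{lem:matrix} and \eqref{eq:coef},
\[
\norm{h'-h''}\leqslant\eps\big(\pi+\tfrac43+\tfrac43+1\big)\norm a_2\leqslant8\eps\norm h.
\]
This proves the first assertion.

For the second, take $c=b/\sigma$, $a_{s,l}=c_s/\sqrt L$ and $v=-\eps JAc\in V$. Then \eqref{eq:decomp} reads $h=\eps y+g$, where $g$ is orthogonal to $y$ and $\norm g\leqslant1$. Consequently,
\[
\Norm{y-\frac\eps{1+\eps^2}h}^2\leqslant\frac1{(1+\eps^2)^2}+\frac{\eps^2}{(1+\eps^2)^2}=\frac1{1+\eps^2}<\gamma^2.
\]
It remains to approximate $v$ by a finite combination of the functions \eqref{eq:chars}.
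\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Fix $k_0$ as in Lemma~\ref{lem:model}, and regard $(z,\zeta)$ as one variable in $\T^d$, where $d=nR+nL$. For $\tau>0$, put
\[
w_\tau(x)=w(x)\,W\big(x,\omega_\tau(x)\big).
\]
This is a weight by \eqref{eq:sym}. By \eqref{eq:cost} and Lemma~\ref{lem:equi}, we have $\norm{w_\tau-w}_1<\delta$ for all large $\tau$.

The substitution $(z,\zeta)=\omega_\tau(x)$ turns the terms of $\Phi$ into exponentials $\chi_{\lambda_1},\ldots,\chi_{\lambda_m}$, with frequencies depending on $\tau$. It leaves $y$ and $E$ unchanged. Consider the finite family consisting of these exponentials, a basis for $E$, and $y$. By Lemma~\ref{lem:equi}, its Gram matrix in $H(w_\tau)$ converges to the Gram matrix of the corresponding family in $L_2(P)$. In $L_2(P)$, the sequence $\Phi$ and the basis for $E$ are each linearly independent, and their spans are orthogonal. Lemma~\ref{lem:model} therefore gives (b), (c) and (d) with $w'=w_\tau$, once $\tau$ is large enough.
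\end{proof}

\section{A Schauder basis of translates for \texorpdfstring{$L_2(\R)$}{L2(R)}}\label{sec:A}

Each application of Proposition~\ref{prop:block} reduces the distance to a chosen target by a fixed factor. We obtain completeness by returning to every target infinitely often.

\begin{prop}\label{prop:weight}
Let $w_0$ be a weight and $0<\eps<1$. There are a weight $w$ with $\norm{w-w_0}_1\leqslant\eps$ and real numbers $\lambda_j$ such that $(\chi_{\lambda_j})_{j=1}^\infty$ is a Schauder basis for $H(w)$ with constant at most $(1+10\eps)(1+\eps)^3$.
\end{prop}

\begin{proof}
Let $\gamma<1$ be as in Section~\ref{sec:block}. Choose $\delta_n>0$ with $\prod_n(1+\delta_n)\leqslant1+\eps$, and a sequence $(\nu_n)$ in which every rational number occurs infinitely often. We construct weights $w_n$ and finite sequences of exponentials with spans $G_n$. Write $E_0=\{0\}$ and $E_n=G_1\oplus\cdots\oplus G_n$, and let $\norm\cdot_{(n)}$ and $\dist_n$ refer to $H(w_n)$. We require the following.
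\begin{enumerate}
\item[(i)] $\norm{w_n-w_{n-1}}_1<\delta_n$, and the set
\[
Z_n=\big\{x\in[-n,n]\;\big|\;|w_n(x)-w_{n-1}(x)|>2^{-n}w_{n-1}(x)\big\}
\]
has Lebesgue measure less than $2^{-n}$.
\item[(ii)] On $E_{n-1}+\spa\{\chi_{\nu_1},\ldots,\chi_{\nu_n}\}$, each of the norms $\norm\cdot_{(n)}$ and $\norm\cdot_{(n-1)}$ is at most $1+\delta_n$ times the other.
\item[(iii)] If $h\in E_{n-1}$, $g\in G_n$, and $g'$ is a partial sum of $g$, then
\[
\norm h_{(n)}\leqslant(1+\delta_n)\norm{h+g}_{(n)},\qquad\norm{h+g'}_{(n)}\leqslant(1+10\eps)\norm{h+g}_{(n)}.
\]
\item[(iv)] $\dist_n(\chi_{\nu_n},E_n)\leqslant\gamma\,\dist_{n-1}(\chi_{\nu_n},E_{n-1})$.
\end{enumerate}

Suppose that $w_{n-1}$ and $E_{n-1}$ have been chosen. Write $\chi_{\nu_n}=u+dy$, where $u\in E_{n-1}$, $d=\dist_{n-1}(\chi_{\nu_n},E_{n-1})$, and $y\in\ku P$ is a unit vector of $H(w_{n-1})$ orthogonal to $E_{n-1}$. If $d=0$, any such $y$ will do. Apply Proposition~\ref{prop:block} to $w_{n-1}$, $E_{n-1}$ and $y$, with a small $\delta$, to obtain $w_n$ and $G_n$.

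Property (d) gives (iv). We have $\int_{Z_n}w_{n-1}\leqslant2^n\delta$ by (a), and $w_{n-1}>0$ almost everywhere, so (i) holds for small $\delta$. So does (ii), since it concerns a fixed finite-dimensional space of bounded functions. Finally, (c) gives
\[
\Big|\norm{h+g}_{(n)}^2-\norm h_{(n)}^2-\norm g_{(n)}^2\Big|\leqslant\delta\big(\norm h_{(n)}^2+\norm g_{(n)}^2\big)\qquad(h\in E_{n-1},\;g\in G_n).
\]
For small $\delta$, this shows that $E_{n-1}\cap G_n=\{0\}$ and, together with (b), yields (iii).

By (i), the sequence $(w_n)$ converges in $L_1(\R)$ to an even function $w$ with $\norm{w-w_0}_1\leqslant\eps$. By the Borel--Cantelli lemma, almost every $x$ belongs to only finitely many $Z_n$, so $w_n(x)$ has a strictly positive limit almost everywhere. Thus $w$ is a weight. For $h\in\ku P$, we have $\norm h_{(n)}\to\norm h_w$. Hence, by (ii), each of $\norm\cdot_w$ and $\norm\cdot_{(n)}$ is at most $1+\eps$ times the other on $E_n+\spa\{\chi_{\nu_1},\ldots,\chi_{\nu_n}\}$.

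Let $(\chi_{\lambda_j})$ list the blocks one after another. Take $h\in E_M$, and let $h_j\in E_j$ be its partial sum at the end of block $j$. By (ii) and (iii),
\[
\norm{h_{j-1}}_{(j-1)}\leqslant(1+\delta_j)^2\norm{h_j}_{(j)}\qquad(j\leqslant M).
\]
If $h'$ is a partial sum of $h$ ending in block $n$, it follows that
\[
\norm{h'}_w\leqslant(1+10\eps)\norm{h_n}_{(n)}\prod_{j>n}(1+\delta_j),\qquad
\norm{h_n}_{(n)}\leqslant\norm h_w\prod_{j>n}(1+\delta_j)^2.
\]
So $(\chi_{\lambda_j})$ is $(1+10\eps)(1+\eps)^3$-basic in $H(w)$.

It remains to see that the span is dense. Fix a rational $\nu$ and put $d_n=\dist_n(\chi_\nu,E_n)$. By (ii), we have $d_n\leqslant(1+\delta_n)d_{n-1}$ for all large $n$. By (iv), we have $d_n\leqslant\gamma d_{n-1}$ infinitely often. Therefore $d_n\to0$. Since $\dist_w(\chi_\nu,E_n)\leqslant(1+\eps)d_n$ for large $n$, the closed span of $(\chi_{\lambda_j})$ contains every rational exponential. It is thus all of $H(w)$.
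\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremA}]
After adding a small multiple of $e^{-x^2}$ to $\hat f_0$ on its zero set, we may assume that $w_0=|\hat f_0|^2$ is a weight. Apply Proposition~\ref{prop:weight} with a sufficiently small parameter, and define a real function $f$ by $\hat f=\hat f_0\sqrt{w/w_0}$. Then $|\hat f|^2=w$ and
\[
\norm{f-f_0}_2^2=\int\big(\sqrt w-\sqrt{w_0}\big)^2\leqslant\norm{w-w_0}_1.
\]
The isometry of Section~\ref{sec:prelim} carries $(\chi_{\lambda_j})$ to $(T_{\lambda_j}f)$.
\end{proof}

\begin{rem}
As $f$ is real valued, the same translates form a basis for the complex space $L_2(\R)$, with the same constant.
\end{rem}

\section{Positive bases for \texorpdfstring{$L_p(\R)$}{Lp(R)}}\label{sec:B}

Throughout this section, $1<p<\infty$ and implicit constants depend only on $p$. We begin with a positive conditional basis for $\ell_p^n$, given by discrete fractional integration.

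\begin{lemme}\label{lem:positive}
For every $\delta>0$, there are $n\in\N$, an invertible $n\times n$ matrix $V$ with non-negative entries, a vector $u\geqslant0$ in $\ell_p^n$, and functionals $\rho$ and $\psi\geqslant0$ on $\ell_p^n$ such that
\begin{enumerate}
\item $\norm{V^{-1}}\leqslant2$ and $\norm{Ve_j}\lesssim1$ for all $j$,
\item $\big\lVert\bigvee_k|VQ_ka|\big\rVert\lesssim\norm{Va}$ for all $a\in\ell_p^n$,
\item $\norm u\leqslant2$ and $\norm\rho=\rho(u)=1$,
\item $\norm\psi\leqslant\delta$ and $|\rho(Ve_j)|\leqslant\psi(Ve_j)$ for all $j$.
\end{enumerate}
\end{lemme}

\begin{proof}
Fix $1<q<p$ and $0<\alpha<1/q'$, depending only on $p$, and write
\[
(1-z)^{-\alpha}=\sum_{r\geqslant0}c_rz^r,\qquad(1-z)^\alpha=1-\sum_{r\geqslant1}\pi_rz^r.
\]
Then $1=c_0>c_1>\cdots>0$ and $c_r\asymp(r+1)^{\alpha-1}$, while $0<\pi_r\lesssim r^{-1-\alpha}$ and $\sum\pi_r=1$. Let $V_{st}=c_{s-t}$ for $s\geqslant t$ and $V_{st}=0$ otherwise. Its inverse is lower triangular, with $1$ on the diagonal and $-\pi_{s-t}$ below it. Since $(1-\alpha)p>1$, this gives (1).

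For (2), put $x=Va$ and
\[
x^*(s)=\sup_{R\in\N}\Big(\frac1R\sum_{|t-s|\leqslant R}|x_t|^q\Big)^{1/q}.
\]
The Hardy--Littlewood maximal theorem gives $\norm{x^*}_p\lesssim\norm x_p$, so it suffices to prove that $|(VQ_ka)_s|\lesssim x^*(s)$. If $s\leqslant k$, then $(VQ_ka)_s=x_s$. Suppose that $s>k$. The vector $a'=V^{-1}Q_kx$ agrees with $a$ on the first $k$ coordinates, and $a'_r=-\sum_{t\leqslant k}\pi_{r-t}x_t$ for $r>k$. As $(Va')_s=0$, we obtain
\[
(VQ_ka)_s=\sum_{t\leqslant k}H_tx_t,\qquad H_t=\sum_{k<r\leqslant s}c_{s-r}\pi_{r-t}.
\]
Put $\Delta=s-k$ and $d=k+1-t$. Since $r-t\geqslant d$, we always have $H_t\lesssim\Delta^\alpha d^{-1-\alpha}$. If $d\leqslant\Delta$, then splitting the sum according to whether $s-r\geqslant\Delta/2$ gives
\[
H_t\lesssim\Delta^{\alpha-1}d^{-\alpha}+\Delta^{-1}\lesssim\Delta^{\alpha-1}d^{-\alpha}.
\]
By H\"older's inequality and $\alpha q'<1$, the terms with $d\leqslant\Delta$ contribute at most a constant times
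\[
\Delta^{\alpha-1}\cdot\Delta^{1/q'-\alpha}\cdot\Delta^{1/q}x^*(s)=x^*(s).
\]
For $i\geqslant0$, the terms with $2^i\Delta<d\leqslant2^{i+1}\Delta$ contribute at most a constant times $2^{-i\alpha}x^*(s)$. Summing over $i$ proves (2).

Finally, take $n=4m$, put $\theta=(2m)^{-1/p'}$ and $S_m=c_0+\cdots+c_{2m}$, and define
\[
\rho(x)=\theta\sum_{s\leqslant2m}(-1)^sx_s,\qquad
u=\frac1{\theta m}\sum_{s\leqslant m}e_{2s},\qquad
\psi(x)=\frac\theta{S_m}\sum_{s\leqslant4m}x_s.
\]
Then (3) holds, and $\norm\psi\leqslant2/S_m\leqslant\delta$ for large $m$. If $j>2m$, then $\rho(Ve_j)=0$. If $j\leqslant2m$, then the alternating series estimate gives $|\rho(Ve_j)|\leqslant\theta\leqslant\psi(Ve_j)$.
\end{proof}

Write $\one_k$ for the indicator function of $[k,k+1)$. The span of these functions has closure isometric to $\ell_p(\Z)$, and averaging over the unit intervals is a contractive projection onto it. The kernel of that projection is $[h_i]$, where $(h_i)$ lists the $L_p$-normalized mean-zero Haar functions of all the unit intervals, with every dyadic interval appearing after its parent. By Doob's inequality, $(h_i)$ satisfies \eqref{eq:max}. For $p\geqslant2$, interpolation between $L_2$ and $L_\infty$ also gives
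\begin{equation}\label{eq:haar}
\Big(\sum_i|\beta_i|^p\Big)^{1/p}\leqslant\Norm{\sum_i\beta_ih_i}_p.
\end{equation}

We prove Theorem~B in a form which leaves some unit intervals free for use in the next section.

\begin{prop}\label{prop:positive}
Let $D\subseteq\Z$ have infinite complement, and put $U=[\one_k]_{k\in D}$. There is a bounded basic sequence $(x_i)$ of non-negative, compactly supported functions such that $L_p(\R)=[x_i]\oplus U$. If $p\geqslant2$, then $(x_i)$ satisfies \eqref{eq:max} and
\begin{equation}\label{eq:lower}
\norm a_p\lesssim\Norm{\sum_ia_ix_i}_p.
\end{equation}
\end{prop}

\begin{proof}
Let $n_i,V_i,u_i,\rho_i,\psi_i$ be given by Lemma~\ref{lem:positive} for $\delta=2^{-i-1}$. Partition $\Z\setminus D$ into sets $K_i$ of size $n_i$, and identify $[\one_k]_{k\in K_i}$ with $\ell_p^{n_i}$. We extend $\psi_i$ to $L_p(\R)$ by composing it with $g\mapsto\big(\int g\one_k\big)_{k\in K_i}$. Define
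\[
z_{i,0}=u_i,\qquad z_{i,j}=V_ie_j+\rho_i(V_ie_j)h_i\quad(1\leqslant j\leqslant n_i),
\]
and order these vectors lexicographically. They are uniformly bounded.

Consider a finite sum $g=\sum a_{i,j}z_{i,j}$, and put $a_i=(a_{i,j})_{j\geqslant1}$. Then
\[
g=\sum_i(g_i+\beta_ih_i),\qquad g_i=a_{i,0}u_i+V_ia_i,\qquad\beta_i=\rho_i(V_ia_i).
\]
Set $t_i=\norm{g_i}+|\beta_i|$. Since $a_{i,0}=\rho_i(g_i)-\beta_i$, we have
\begin{equation}\label{eq:ti}
|a_{i,0}|\leqslant t_i,\qquad\norm{V_ia_i}\leqslant3t_i,\qquad\norm{a_i}\leqslant6t_i.
\end{equation}
In particular, $z_{i,0},\ldots,z_{i,n_i}$ are linearly independent, so they span $[\one_k]_{k\in K_i}\oplus\R h_i$. Thus $L_p(\R)=[z_{i,j}]\oplus U$.

Let $M_i$ be the supremum of the moduli of the partial sums of $\sum_ja_{i,j}z_{i,j}$. By \eqref{eq:ti} and Lemma~\ref{lem:positive}(2), we have $\norm{M_i}\lesssim t_i$. Every partial sum of $g$ is of the form $\sum_{i<I}g_i+\sum_{i<I}\beta_ih_i$ plus a function dominated by $M_I$. Now $\norm{\sum g_i}\leqslant\norm g$ and $\norm{\sum\beta_ih_i}\leqslant2\norm g$, the $g_i$ are disjoint, and $(h_i)$ is basic. So $t_i\lesssim\norm g$, and $(z_{i,j})$ is basic.

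If $p\geqslant2$, then \eqref{eq:haar} gives $\sum t_i^p\lesssim\norm g^p$. Together with \eqref{eq:ti}, this is the estimate \eqref{eq:lower} for $(z_{i,j})$. Furthermore, all partial sums of $g$ are dominated by
\[
\sum_i|g_i|+\bigvee_I\Big|\sum_{i<I}\beta_ih_i\Big|+\Big(\sum_iM_i^p\Big)^{1/p},
\]
whose norm is $\lesssim\norm g$. So $(z_{i,j})$ satisfies \eqref{eq:max}.

Finally, define $Sg=g+\sum_i\psi_i(g)|h_i|$. This is a positive operator with $\norm{S-I}\leqslant1/2$, and hence an automorphism of $L_p(\R)$. It is the identity on $U$. We have $Sz_{i,0}\geqslant0$ and, by Lemma~\ref{lem:positive}(4),
\[
Sz_{i,j}=V_ie_j+\rho_i(V_ie_j)h_i+\psi_i(V_ie_j)|h_i|\geqslant0\qquad(j\geqslant1).
\]
Let $(x_i)$ enumerate the $Sz_{i,j}$ in order. The inequality \eqref{eq:max} is preserved because $S$ is positive and invertible, and the remaining properties are preserved by any automorphism fixing $U$.
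\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremB}]
Take $D=\emptyset$ in Proposition~\ref{prop:positive} and apply Proposition~\ref{prop:order}.
\end{proof}

\section{Order bases of translates}\label{sec:C}

We first rule out $p\leqslant2$. The compactness argument at the end of the proof is of the kind used in \cite{OSSZ}.

\begin{prop}\label{prop:negative}
If $1\leqslant p\leqslant2$, then no sequence $(T_{\lambda_n}f)$ is an order basis for $L_p(\R)$.
\end{prop}

\begin{proof}
Suppose otherwise. By Proposition~\ref{prop:order}, the sequence is a Schauder basis satisfying \eqref{eq:max}. In particular, $\norm f_p\leqslant C\norm{T_{\lambda_n}f-T_{\lambda_m}f}_p$ for $n\neq m$. By continuity of translation, the $\lambda_n$ are $\eta$-separated for some $\eta>0$. Choose an open interval $I$ of length $\eta$ with $c=\norm{f\one_I}_p>0$.

Let $g=\sum a_nT_{\lambda_n}f$. Each $|a_nT_{\lambda_n}f|$ is at most twice the supremum of the moduli of the partial sums of $g$. Since the intervals $I+\lambda_n$ are disjoint, \eqref{eq:max} gives $c\norm a_p\leqslant2C\norm g_p$.

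The intervals $I-\lambda_n$ are also disjoint, so the numbers $t_n=\norm{\one_IT_{\lambda_n}f}_p$ satisfy $\sum t_n^p<\infty$. As $p'\geqslant p$, H\"older's inequality yields
\[
\Norm{\one_I\sum_{n>N}a_nT_{\lambda_n}f}_p\leqslant\frac{2C}c\Big(\sum_{n>N}t_n^p\Big)^{1/p}\norm g_p.
\]
Thus multiplication by $\one_I$ is a norm limit of finite-rank operators on $L_p(\R)$, which is impossible.
\end{proof}

For the rest of the section, let $2<p<\infty$. Put $d_j=\one_{2^j}$ for $j\in\N$, and let $U=[d_j]$. Let $(x_i)$ be given by Proposition~\ref{prop:positive} for $D=\{2,4,8,\ldots\}$.

Given positive integers $N_i$, divide $\N$ into consecutive intervals $J_i$ of length $N_i$, and define
\[
u_i=N_i^{-1/p}\sum_{j\in J_i}d_j,\qquad y_{2i-1}=x_i,\qquad y_{2i}=u_i.
\]
Note that $y_i$ is non-negative, has compact support, and is determined by $N_1,\ldots,N_{i-1}$. Set
\begin{equation}\label{eq:bj}
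b_j=d_j+2N_i^{-1/p'}y_i\qquad(j\in J_i).
\end{equation}
It is the inclusion of the averages $u_i$ among the $y_i$ that makes $(b_j)$ complete.

\begin{lemme}\label{lem:bj}
The sequence $(b_j)$ has dense span in $L_p(\R)$ and satisfies \eqref{eq:max}. Moreover, there is a constant $C_0$, independent of $(N_i)$, such that
\[
\norm a_p\leqslant C_0\Norm{\sum_ja_jb_j}_p
\]
for all finitely supported $a$.
\end{lemme}

\begin{proof}
The implicit constants below do not depend on $(N_i)$. Let $g=\sum a_jb_j$ and $\alpha_i=N_i^{-1/p'}\sum_{j\in J_i}a_j$. The components of $g$ in $[x_i]\oplus U$ are
\[
g_X=2\sum_i\alpha_{2i-1}x_i,\qquad g_U=\sum_ja_jd_j+2\sum_i\alpha_{2i}u_i,
\]
and both have norm $\lesssim\norm g$. Put $r=\norm{(\alpha_{2i-1})_i}_p$ and $s=\norm{(\alpha_{2i})_i}_p$. By \eqref{eq:lower}, we have $r\lesssim\norm g$. The map
\[
U\longrightarrow\ell_p,\qquad\sum_j\beta_jd_j\longmapsto\Big(N_i^{-1/p'}\sum_{j\in J_i}\beta_j\Big)_i
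\]
is a contraction and sends $g_U$ to $(\alpha_i+2\alpha_{2i})_i$. Hence $2s\leqslant\norm{g_U}+r+s$, so $s\lesssim\norm g$. It follows that $\norm a_p\leqslant\norm{g_U}+2s\lesssim\norm g$.

Let $m_i=\big(\sum_{j\in J_i}|a_j|^p\big)^{1/p}$. A partial sum of $g$ ending in $J_I$ is the sum of an initial part of $\sum a_jd_j$, of $2\sum_{i<I}\alpha_iy_i$, and of a multiple $2\theta y_I$ with $|\theta|\leqslant m_I$. All partial sums are therefore dominated by
\[
\sum_j|a_j|d_j+2\bigvee_k\Big|\sum_{i\leqslant k}\alpha_{2i-1}x_i\Big|+2\sum_i|\alpha_{2i}|u_i+2\Big(\sum_im_i^py_i^p\Big)^{1/p}.
\]
The second term has norm $\lesssim\norm{g_X}$, since $(x_i)$ satisfies \eqref{eq:max}. The others have norm $\lesssim\norm a_p$. This proves \eqref{eq:max}.

Finally, the space $[b_j]$ contains $N_i^{-1/p}\sum_{j\in J_i}b_j=u_i+2y_i$ for every $i$. In particular, it contains $u_{2i}+2u_i$. By iteration, it contains $u_i-(-1/2)^ku_{2^ki}$ for every $k$, and hence it contains $u_i$. It then contains every $y_i$ and, by \eqref{eq:bj}, every $d_j$. Thus $[b_j]=L_p(\R)$.
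\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremC}]
By Proposition~\ref{prop:negative}, only the case $p>2$ remains. For a compactly supported $y\in L_p(\R)$, put $\norm y_*=\sum_{k\in\Z}\norm{y\one_k}_p$. The integer translates of each $y\one_k$ are disjoint, so
\begin{equation}\label{eq:young}
\Norm{\sum_{k\in\Z}\beta_kT_ky}_p\leqslant\norm\beta_p\norm y_*.
\end{equation}
Since $p>2$ and $y_i$ depends only on $N_1,\ldots,N_{i-1}$, we can choose the $N_i$ recursively so that
\begin{equation}\label{eq:Ni}
\sum_{i=1}^\infty2N_i^{2/p-1}\norm{y_i}_*\leqslant\frac1{2C_0}.
\end{equation}
Define
\[
f=\one_0+\sum_{i=1}^\infty2N_i^{-1/p'}\sum_{k\in J_i}T_{-2^k}y_i.
\]
As $1/p-1/p'=2/p-1$, the series converges in $L_p(\R)$ by \eqref{eq:young} and \eqref{eq:Ni}. Clearly $f\geqslant0$. Moreover, $T_{2^j}f=b_j+r_j$, where
\[
r_j=\sum_{i=1}^\infty2N_i^{-1/p'}\sum_{k\in J_i\setminus\{j\}}T_{2^j-2^k}y_i\geqslant0.
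\]
The integers $2^j-2^k$ are distinct as $(j,k)$ ranges over the pairs with $j\neq k$. We apply \eqref{eq:young} separately for each $i$, and then \eqref{eq:Ni} and Lemma~\ref{lem:bj}, to get
\begin{equation}\label{eq:error}
\Norm{\sum_j|a_j|r_j}_p\leqslant\norm a_p\sum_i2N_i^{2/p-1}\norm{y_i}_*\leqslant\frac12\Norm{\sum_ja_jb_j}_p.
\end{equation}
Hence $b_j\mapsto T_{2^j}f$ extends to an automorphism of $L_p(\R)$, and the translates have dense span. Finally,
\[
\bigvee_m\Big|\sum_{j\leqslant m}a_jT_{2^j}f\Big|\leqslant\bigvee_m\Big|\sum_{j\leqslant m}a_jb_j\Big|+\sum_j|a_j|r_j.
\]
By Lemma~\ref{lem:bj} and \eqref{eq:error}, the sequence $(T_{2^j}f)$ therefore satisfies \eqref{eq:max}. Proposition~\ref{prop:order} completes the proof.
\end{proof}

\end{document}
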